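\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}

\title{Bounds for books and induced matchings in dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, for every $c<1/4$, graphs with $n$ vertices and at least $cn^2$ edges in which each edge lies in at least one and at most $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))$ triangles. The previous bound in this problem of Erd\H{o}s and Rothschild, due to Fox and Loh, was $n^{O(1/\log\log n)}$.

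We obtain the same improvement for the nearly complete Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov. We also show that a graph missing only $n^{2-\gamma}$ edges can be split into $n^{1+O(\gamma^{1/3})}$ induced matchings. Since $\Omega(n^{1+2\gamma})$ matchings are needed, the trade-off between the two exponents is polynomial. The earlier bounds were exponentially far apart.

The method also reduces the number of channels in a communication problem of Birk, Linial and Meshulam from exponential to polynomial, and it improves a theorem of Pach and Tomon on rainbow arithmetic progressions.
\end{abstract}

\section{Introduction}

One of the first results obtained by the regularity method is the theorem of Ruzsa and Szemer\'edi \cite{RuSz} that an $n$-vertex graph in which each edge belongs to exactly one triangle has $o(n^2)$ edges. A matching in a graph is {\it induced} if its vertices span no further edges. An equivalent form of the theorem is that an $n$-vertex graph whose edges can be split into $n$ induced matchings has $o(n^2)$ edges. Using Behrend's progression-free sets \cite{Be}, Ruzsa and Szemer\'edi showed that in both forms there can be as many as $n^2e^{-O(\sqrt{\log n})}$ edges.

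If we insist on a graph of positive density, we must therefore allow more triangles on an edge, or more matchings. For a long time, all known examples lost a power of $n$ here. Fox and Loh \cite{FoLo}, for triangles, and Alon, Moitra and Sudakov \cite{AMS}, for matchings, then showed that a factor of $n^{O(1/\log\log n)}$ is enough. As far as we know, these bounds have not been improved since. In this paper we replace this factor by one of Behrend type, that is, of the form $\exp((\log n)^{\theta})$ with $\theta<1$. Our bounds are expressed through the function
$$\Phi(n,\epsilon)=(\log n)^{2/3}\left(\log\frac{\log n}{\epsilon}\right)^{1/3},$$
defined for $n\geq 3$ and $0<\epsilon\leq 1/2$.

The idea behind the construction comes from the work of Conlon and Fox \cite{CoFo} on the number of irregular pairs in Szemer\'edi's regularity lemma, which builds on that of Gowers \cite{Go}. They take a long chain of finer and finer partitions and plant a {\it sparse} random structure at each level. Each level has only a modest job: it forces a regular partition which follows one member of the chain to follow the next. Because the levels are sparse, a large number of them fit into a graph of small density. We build the {\it complement} of our graph in this way. It is a union of sparse random pieces, one for each distance scale, and each piece forces two edges of a matching which are close at one scale to be close at the next. The constructions in \cite{AMS,FoLo} use a single scale.

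\subsection{The problem of Erd\H{o}s and Rothschild}

A {\it book} of size $h$ is a set of $h$ triangles with a common edge. Let $h(n,c)$ be the largest integer such that every $n$-vertex graph with at least $cn^2$ edges, each of which lies in a triangle, contains a book of size $h(n,c)$. Erd\H{o}s and Rothschild (see \cite{Er}) asked for estimates of this function.

For $c>1/4$ it is linear in $n$, by a theorem of Edwards and of Khad\v{z}iivanov and Nikiforov (see \cite{BoNi}). For fixed $0<c<1/4$, Szemer\'edi observed that it tends to infinity, and Fox's bound for the triangle removal lemma \cite{Fo} gives $h(n,c)\geq 2^{\Omega(\log^* n)}$, where $\log^*$ is the iterated logarithm. Alon and Trotter showed that $h(n,c)=O(\sqrt n)$, and Erd\H{o}s asked whether $h(n,c)$ is always at least a power of $n$. Fox and Loh \cite{FoLo}, whose paper recounts this history, answered him by proving that $h(n,c)\leq n^{O(1/\log\log n)}$. We prove the following bound.

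\begin{theorem}\label{books}
There is an absolute constant $C$ such that, for all $n\geq 3$ and $0<\epsilon<1/4$,
$$h\left(n,\tfrac14-\epsilon\right)\leq e^{C\Phi(n,\epsilon)}.$$
In particular, $h(n,c)\leq \exp\left(O\left((\log n)^{2/3}(\log\log n)^{1/3}\right)\right)$ for every fixed $0<c<1/4$.
\end{theorem}

This does not determine $h(n,c)$, and the lower bound remains far away. However, the exponent $2/3$ cannot be brought below $1/2$ without beating the Behrend-type bound in the theorem of Ruzsa and Szemer\'edi (see Proposition \ref{barrier}).

\subsection{Nearly complete Ruzsa--Szemer\'edi graphs}

Let $t(n,\epsilon)$ be the least $t$ for which some $n$-vertex graph with at least $(1-\epsilon)\binom n2$ edges is an edge-disjoint union of $t$ induced matchings. The complete graph needs $\binom n2$ matchings. Alon, Moitra and Sudakov \cite{AMS} disproved a conjecture of Meshulam by showing that $t(n,\epsilon)\leq n^{1+O(1/\log\log n)}$ for every fixed $\epsilon>0$. Their graphs have since been studied from the point of view of communication complexity \cite{AlSh,LPS}.

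\begin{theorem}\label{matchings}
There is an absolute constant $C$ such that $t(n,\epsilon)\leq ne^{C\Phi(n,\epsilon)}$ for all $n\geq 3$ and $0<\epsilon\leq 1/2$.
\end{theorem}

The range $\epsilon=n^{-\gamma}$, with $\gamma$ small and fixed, is of particular interest. Here the construction and the lower bound argument of \cite{AMS} give
$$\Omega(n^{1+2\gamma})\leq t(n,n^{-\gamma})\leq n^{1+O(1/\log(1/\gamma))}.$$
Thus, for a graph made of $n^{1+\delta}$ induced matchings, the best possible $\gamma$ was only known to lie between $e^{-O(1/\delta)}$ and $\delta/2$. There was a similar gap for books in graphs with just under $n^2/4$ edges. These were studied by Bollob\'as and Nikiforov \cite{BoNi} and by Potechin \cite{Po}, who proved that $h(n,\frac14-n^{-\gamma})=\Omega(n^{2\gamma})$ for $0<\gamma\leq 1/3$. Our results show that in both problems the true dependence is polynomial, though they do not identify the power.

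\begin{corollary}\label{tradeoff}
There is an absolute constant $C$ such that, for every $0<\gamma\leq 1/3$ and all sufficiently large $n$,
$$\Omega(n^{1+2\gamma})\leq t(n,n^{-\gamma})\leq n^{1+C\gamma^{1/3}}\qquad\text{and}\qquad \Omega(n^{2\gamma})\leq h\left(n,\tfrac14-n^{-\gamma}\right)\leq n^{C\gamma^{1/3}}.$$
\end{corollary}

\subsection{Shared channels}

Birk, Linial and Meshulam \cite{BLM} considered $n$ stations which must all send messages to one another over $k$ shared channels. Each pair of stations is assigned to a channel, and the pairs which can use a channel at the same time without interference form an induced matching. The task is therefore to split a complete graph, or a complete bipartite graph, into $k$ graphs, each of which is a union of few induced matchings. Alon, Moitra and Sudakov \cite{AMS} showed that $k=2^{O(1/\delta)}$ channels suffice for $n^{1+\delta}$ matchings. We show that $O(\delta^{-3})$ channels suffice.

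\begin{theorem}\label{channels}
There is an absolute constant $C$ such that, for every positive integer $k$ and all sufficiently large $n$, the edges of $K_n$ can be partitioned into $k$ graphs, each of which is an edge-disjoint union of at most $n^{1+Ck^{-1/3}}$ of its induced matchings.
\end{theorem}

\subsection{Colorings of the integers}

The three theorems above all come from one arithmetic statement. A {\it partial coloring} of a set assigns colors to some of its elements. We call a partial coloring of $[n]=\{1,\ldots,n\}$ {\it midpoint-free} if there are no distinct $x$ and $y$ of the same color for which $(x+y)/2$ is a colored integer. Note that the midpoint is not allowed to have any color at all.

\begin{theorem}\label{midpoint}
For all $n\geq 3$ and $0<\epsilon\leq 1/2$, there is a midpoint-free partial coloring of $[n]$ which uses at most $e^{100\Phi(n,\epsilon)}$ colors and leaves at most $\epsilon n$ elements uncolored.
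\end{theorem}

The link between such colorings and induced matchings is due to Pach and Tomon \cite{PaTo}. They asked for more, namely, that every three-term progression of colored integers be {\it rainbow}, that is, receive three different colors. They showed that for each $\beta>0$ this can be achieved with $n^\beta$ colors, leaving a polynomially small fraction of $[n]$ uncolored. A variant of our construction gives a bound of Behrend type for their problem as well.

\begin{theorem}\label{rainbow}
For all sufficiently large $n$, all but at most $n/\log n$ elements of $[n]$ can be colored with $\exp\left(O\left((\log n)^{6/7}\log\log n\right)\right)$ colors so that every nontrivial three-term progression of colored integers is rainbow.
\end{theorem}

In Theorems \ref{midpoint} and \ref{rainbow}, each color class is free of three-term progressions. By the theorem of Kelley and Meka \cite{KeMe}, at least $\exp(\Omega((\log n)^{1/12}))$ colors are therefore needed. Both bounds thus have the correct form, apart from the power of $\log n$.

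Let us sketch the proof of Theorem \ref{midpoint}. Following Behrend, we view integers as points of a grid in $\R^d$. Almost all of the volume of a ball of radius $R$ lies within distance about $R/d$ of its boundary, so we can afford to leave the rest of the ball, its {\it core}, uncolored. If two points of the ball are at distance much more than $R/\sqrt d$, their midpoint lies in the core. This use of convexity and concentration is the mechanism of \cite{AMS,FoLo,PaTo}. Applied once, it gains only a power of $d$ in distance, which is the source of the $\log\log n$ in the earlier bounds.

We apply it at every scale. To deal with pairs at distance about $\rho$, we cover space by random balls of radius somewhat less than $\rho\sqrt d$ and remove their cores. The color of a point must ensure that two nearby points of the same color belong to the same ball. As the balls are much larger than $\rho$, only about $e^{\sqrt d}$ of them come within distance $\rho$ of a given point. Each scale thus costs a factor of about $e^{\sqrt d}$ in the number of colors, while it lets us double the side of the grid and so multiply $n$ by $2^d$. Covering by random balls is a standard device, used for instance by Rogers \cite{Ro} and, for partitioning Euclidean space, by Charikar et al.\ \cite{CCGGP}.

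\vspace{0.2cm}
\noindent{\bf Organization}

Section \ref{tools} records some elementary facts. Section \ref{construction} contains the main construction and the proof of Theorem \ref{midpoint}. We deduce the results on induced matchings in Section \ref{matchsection} and those on books in Section \ref{booksection}. Theorem \ref{rainbow} is proved in Section \ref{rainbowsection}, and we end with some open questions. Logarithms are natural unless a base is shown, $\|\cdot\|$ is the Euclidean norm, and constants have been chosen for convenience.

\section{Tools}\label{tools}

We will use convexity only through the parallelogram law. For all $u,v,p\in\R^d$,
\begin{equation}\label{parallelogram}
\left\|\frac{u+v}{2}-p\right\|^2=\frac{\|u-p\|^2+\|v-p\|^2}{2}-\frac{\|u-v\|^2}{4}.
\end{equation}

The smallest distances in the grid will be handled directly, by the following lemma.

\begin{lemma}\label{short}
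There is a coloring of $\Z^d$ with at most $10^d$ colors such that any two distinct points of the same color are congruent modulo $2$ in every coordinate and are at distance more than $\sqrt d$.
\end{lemma}
\begin{proof}
The number of $z\in\Z^d$ with $\|z\|^2\leq d$ is at most
$$\sum_{z\in\Z^d}e^{d-\|z\|^2}=\Big(e\sum_{j\in\Z}e^{-j^2}\Big)^d\leq 5^d.$$
The graph joining distinct points at distance at most $\sqrt d$ therefore has maximum degree less than $5^d$, and the greedy algorithm properly colors it with $5^d$ colors. We refine this coloring by recording the parity of each coordinate.
\end{proof}

To pass from integers to vectors, suppose that $n\leq 2^{dL}$. For $x\in[n]$, let $\phi(x)\in\{0,\ldots,2^L-1\}^d$ be the vector of digits of $x-1$ in base $2^L$. The map $\phi$ is injective, and its image has diameter less than $2^L\sqrt d$.

\begin{lemma}\label{digits}
Let $x,y,z\in[n]$ and $\alpha\in\R$ satisfy $z=\alpha x+(1-\alpha)y$. If $\alpha\phi(x)+(1-\alpha)\phi(y)$ lies in $\{0,\ldots,2^L-1\}^d$, then it is equal to $\phi(z)$.
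\end{lemma}
\begin{proof}
This vector is a base $2^L$ expansion of $\alpha(x-1)+(1-\alpha)(y-1)=z-1$, and such expansions are unique.
\end{proof}

\section{The main construction}\label{construction}

We first treat the pairs of points whose distance lies in one dyadic range, and then superimpose the colorings for the different ranges.

\subsection{A single scale}

\begin{lemma}\label{onescale}
Let $1\leq\lambda\leq d/4$, let $\rho>0$ and let $S\subset\R^d$ be finite. There is a partial coloring of $S$ with at most $e^{10\sqrt{d\lambda}}$ colors, leaving at most $3e^{-\lambda}|S|$ points uncolored, with the following property. If $u$ and $v$ have the same color and $\rho\leq\|u-v\|\leq 2\rho$, then $(u+v)/2$ is not a colored point of $S$.
\end{lemma}
\begin{proof}
By rescaling, we may assume that $\rho=2$. Let
$$R=\sqrt{\frac{d}{4\lambda}}\geq 1\qquad\text{and}\qquad K=\left\lceil e^{9\sqrt{d\lambda}}\right\rceil\leq e^{10\sqrt{d\lambda}}.$$
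Let $\omega$ be the volume of a ball of radius $R$. Choose a cube $X$ which contains every point within distance $R+4$ of $S$, and enlarge it so that $M=\lambda\,\vol(X)/\omega$ is an integer. Pick points $p_1,\ldots,p_M\in X$ and colors $\kappa_1,\ldots,\kappa_M\in[K]$, all uniformly and independently at random. For $u\in S$ and $0\leq r\leq R+4$, we have
\begin{equation}\label{ballprob}
\Pr\left[\|u-p_i\|\leq r\right]=\frac{\lambda}{M}\left(\frac rR\right)^d.
\end{equation}
We say that a point $u\in S$ is
\begin{itemize}
\item {\it uncovered} if there is no $i$ with $\|u-p_i\|\leq R$;
\item {\it deep} if there is an $i$ with $\|u-p_i\|^2\leq R^2-1$;
\item {\it ambiguous} if there are $i\neq j$ with $\kappa_i=\kappa_j$, $\|u-p_i\|\leq R$ and $\|u-p_j\|\leq R+4$.
\end{itemize}
By (\ref{ballprob}), the probability that $u$ is uncovered is $(1-\lambda/M)^M\leq e^{-\lambda}$. The probability that it is deep is at most
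$$\lambda\left(1-R^{-2}\right)^{d/2}\leq\lambda e^{-d/(2R^2)}=\lambda e^{-2\lambda}\leq e^{-\lambda}.$$
Since $4d/R=8\sqrt{d\lambda}$ and $\sqrt{d\lambda}\geq 2\lambda$, a union bound over the ordered pairs $(i,j)$ shows that the probability that $u$ is ambiguous is at most
$$\frac{\lambda^2}{K}\left(1+\frac4R\right)^d\leq\lambda^2e^{-\sqrt{d\lambda}}\leq\lambda^2e^{-2\lambda}\leq e^{-\lambda}.$$
We may therefore fix an outcome in which at most $3e^{-\lambda}|S|$ points are uncovered, deep or ambiguous. Leave these points uncolored. For every other $u\in S$, choose an index $i(u)$ with $\|u-p_{i(u)}\|\leq R$ and give $u$ the color $\kappa_{i(u)}$.

Suppose that $u$ and $v$ have the same color and $2\leq\|u-v\|\leq 4$. Then $\|u-p_{i(v)}\|\leq R+4$. As $u$ is not ambiguous, it follows that $i(u)=i(v)$. Applying (\ref{parallelogram}) with $p=p_{i(u)}$, we get
$$\left\|\frac{u+v}{2}-p\right\|^2\leq R^2-1.$$
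Hence, if $(u+v)/2$ belongs to $S$, it is deep and so is uncolored.
\end{proof}

\subsection{Combining the scales}

When the levels are superimposed, the numbers of colors multiply, while the proportions of uncolored points add.

\begin{proposition}\label{manyscales}
Let $d$ and $L$ be positive integers, let $1\leq\lambda\leq d/4$ and let $n\leq 2^{dL}$. There is a midpoint-free partial coloring of $[n]$ which uses at most $\exp(3d+10L\sqrt{d\lambda})$ colors and leaves at most $3Le^{-\lambda}n$ elements uncolored.
\end{proposition}
\begin{proof}
Let $S=\phi([n])$ and let $\chi_0$ be the coloring from Lemma \ref{short}. For $1\leq i\leq L$, let $\chi_i$ be the partial coloring of $S$ given by Lemma \ref{onescale} with $\rho=2^{i-1}\sqrt d$. If $\phi(x)$ is colored by every $\chi_i$, give $x$ the color
$$\big(\chi_0(\phi(x)),\chi_1(\phi(x)),\ldots,\chi_L(\phi(x))\big).$$
Otherwise, leave $x$ uncolored. As $10\leq e^3$, the number of colors and the number of uncolored elements are as claimed.

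Suppose that $x\neq y$ have the same color and that $z=(x+y)/2$ is an integer. Let $u=\phi(x)$ and $v=\phi(y)$. Since $\chi_0(u)=\chi_0(v)$, the vector $(u+v)/2$ has integer coordinates, and so it equals $\phi(z)$ by Lemma \ref{digits}. We also have $\sqrt d<\|u-v\|<2^L\sqrt d$, so there is an $i$ with $1\leq i\leq L$ and
$$2^{i-1}\sqrt d\leq\|u-v\|\leq 2^i\sqrt d.$$
As $\chi_i(u)=\chi_i(v)$, the point $\phi(z)$ is not colored by $\chi_i$. Hence $z$ is uncolored.
\end{proof}

\subsection{Proof of Theorem \ref{midpoint}}

Let
$$\ell=\log n,\qquad\lambda=\log(6\ell/\epsilon),\qquad\Psi=\ell^{2/3}\lambda^{1/3}.$$
Since $\ell/\epsilon>2$, we have $1<\lambda\leq 4\log(\ell/\epsilon)$, and so $\Psi\leq 1.6\,\Phi(n,\epsilon)$. It is therefore enough to use at most $e^{60\Psi}$ colors. If $\lambda\geq\ell$, then $e^{\Psi}\geq n$ and we may give every element its own color.

We may thus assume that $1<\lambda<\Psi<\ell$. Let $d=\lceil 4\Psi\rceil$ and $L=\lceil\ell/\Psi\rceil$. Then $\lambda\leq d/4$ and $dL\geq 4\ell\geq\log_2n$, so Proposition \ref{manyscales} applies. We also have $d\leq 5\Psi$ and $L\leq 2\ell/\Psi\leq 2\ell$. The proportion of uncolored elements is at most $6\ell e^{-\lambda}=\epsilon$. Since $\ell^2\lambda=\Psi^3$, the logarithm of the number of colors is at most
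$$15\Psi+\frac{20\ell}{\Psi}\sqrt{5\Psi\lambda}=(15+20\sqrt5)\Psi\leq 60\Psi,$$
as required. \hfill$\Box$

\section{Induced matchings}\label{matchsection}

In this section we prove Theorems \ref{matchings} and \ref{channels} and the first half of Corollary \ref{tradeoff}.

\subsection{Proof of Theorem \ref{matchings}}

Apply Theorem \ref{midpoint} with $2n$ and $\epsilon/12$ in place of $n$ and $\epsilon$. This gives a midpoint-free partial coloring $\chi$ of $[2n]$ with $K=e^{O(\Phi(n,\epsilon))}$ colors and at most $\epsilon n/6$ uncolored elements.

Let $G$ be the graph on $[n]$ in which distinct $a$ and $b$ are adjacent if $2a$, $a+b$ and $2b$ are all colored. An uncolored integer $x$ is the sum of at most $n/2$ pairs, and $x/2$ belongs to fewer than $n$ pairs. The number of nonadjacent pairs is therefore at most
$$\frac{3n}{2}\cdot\frac{\epsilon n}{6}\leq\epsilon\binom n2.$$

Give each edge $ab$ with $a<b$ the label
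$$\big(b-a,\ \chi(2a),\ \chi(a+b),\ \chi(2b)\big).$$
There are at most $nK^3$ labels, so it remains to check that the edges with a given label form an induced matching. Let $ab$ and $a'b'$ be distinct edges with the same label, where $a<b$ and $a'<b'$. Then $a'-a=b'-b\neq 0$, and
$$a+a'=\frac{2a+2a'}{2},\qquad b+b'=\frac{2b+2b'}{2},\qquad a+b'=a'+b=\frac{(a+b)+(a'+b')}{2}.$$
Each of these sums is the midpoint of two distinct integers of the same color, and so is uncolored. Since $2a$ and $2b$ are colored, this shows that $b'\neq a$ and $a'\neq b$, so the two edges are disjoint. It also shows that none of $aa'$, $bb'$, $ab'$ and $a'b$ is an edge. \hfill$\Box$

\medskip

Ruzsa--Szemer\'edi graphs are often required to have matchings of equal size. If $G$ is made of $t$ induced matchings, we can cut each of them into pieces with exactly $\lceil\epsilon n^2/t\rceil$ edges and delete what is left over. This removes at most $\epsilon n^2$ further edges, and the pieces remain induced.

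\subsection{The polynomial range}

For fixed $\gamma>0$, we have
\begin{equation}\label{polyrange}
\Phi(n,n^{-\gamma})=\left(\gamma^{1/3}+o(1)\right)\log n.
\end{equation}
The upper bound on $t(n,n^{-\gamma})$ in Corollary \ref{tradeoff} therefore follows from Theorem \ref{matchings}. The lower bound comes from the counting argument of \cite{AMS}, which we include in the form that we need.

\begin{lemma}
If $n\geq 8$ and $0<\epsilon\leq 1/16$, then $t(n,\epsilon)\geq 2^{-8}\min(n/\epsilon^2,n^2)$.
\end{lemma}
\begin{proof}
Suppose that $G$ has at most $\epsilon\binom n2$ nonadjacent pairs and is split into $t$ induced matchings. Let $U$ be the set of vertices with at most $2\epsilon n$ nonneighbors. Then $|U|\geq n/2$, so $U$ spans at least $n^2/8-n/4-\epsilon n^2/2\geq n^2/16$ edges. Restrict the matchings to $U$ and let their sizes be $m_1,\ldots,m_t$.

Let $x,y\in U$ be distinct and nonadjacent. If a matching covers both of them, then the partner of $x$ is a nonneighbor of $y$, and it determines the matching. So at most $2\epsilon n$ matchings cover both $x$ and $y$. The $i$th matching covers $4\binom{m_i}{2}$ nonadjacent pairs, and hence $\sum_i4\binom{m_i}{2}\leq\epsilon^2n^3$. It follows that
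$$\sum_im_i^2\leq\frac{\epsilon^2n^3+n^2}{2}\leq\max(\epsilon^2n^3,n^2).$$
The Cauchy--Schwarz inequality gives $t\sum_im_i^2\geq(n^2/16)^2$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{channels}}

Let $\epsilon=n^{-2/k}$, which is at most $1/2$ for large $n$, and let $G$ be the graph given by Theorem \ref{matchings}. By (\ref{polyrange}), it is an edge-disjoint union of $n^{1+O(k^{-1/3})}$ induced matchings. Place $k$ copies of $G$ on the vertex set of $K_n$, using independent uniformly random bijections. The expected number of pairs which lie in none of the copies is at most $\epsilon^k\binom n2<1$, so some choice of the copies covers $K_n$. Keep each edge in just one of the copies containing it. When edges are deleted from a graph, what remains of an induced matching is still induced, so the resulting $k$ graphs have the required property. \hfill$\Box$

\section{Books}\label{booksection}

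We pass from matchings to books by adding a vertex for each matching. As in \cite{FoLo}, we also blow up the original graph, so that the new vertices form only a small part of the vertex set.

\begin{lemma}\label{blowup}
Let $G$ be a graph with $N$ vertices and $m$ edges which is an edge-disjoint union of $t$ induced matchings. For every positive integer $q$, there is a graph with $2Nq+t$ vertices and at least $2mq^2$ edges in which every edge lies in at least one and at most $q$ triangles.
\end{lemma}
\begin{proof}
For each vertex $x$ of $G$, take two sets $A_x$ and $B_x$ of $q$ vertices each, all of these sets being disjoint. For each ordered pair $(x,y)$ of adjacent vertices, join $A_x$ completely to $B_y$. This gives a bipartite graph with $2mq^2$ edges. For each matching $M$, add a vertex $w_M$ and join it to $A_x\cup B_x$ for every $x$ covered by $M$.

Any triangle consists of a vertex $w_M$, a vertex of some $A_x$ and a vertex of some $B_y$, where $xy$ is an edge of $G$ and $M$ covers $x$ and $y$. Since $M$ is induced, these conditions hold exactly when $xy\in M$. Hence each edge between $A_x$ and $B_y$ is in exactly one triangle, and each edge at $w_M$ is in exactly $q$ triangles.
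\end{proof}

\noindent{\bf Proof of Theorem \ref{books}:}\hspace{1mm}
We always have $h(n,\frac14-\epsilon)\leq n$. If $\epsilon<1/n$, then $\Phi(n,\epsilon)\geq\log n$ and there is nothing to prove. So we assume that $\epsilon\geq 1/n$, which gives $\log(1/\epsilon)\leq\Phi(n,\epsilon)$.

Let $\eta=\epsilon/2$. By Theorem \ref{matchings}, and since $\Phi$ is increasing in its first argument, there is a positive integer $K=e^{O(\Phi(n,\epsilon))}$ such that $t(N,\eta)\leq KN$ whenever $3\leq N\leq n$. Let
$$q=\lceil K/\eta\rceil\qquad\text{and}\qquad N=\left\lfloor\frac{n}{2q+K}\right\rfloor.$$
Note that $q/\eta=e^{O(\Phi(n,\epsilon))}$. If $N<1/\eta$, then $n<(N+1)(2q+K)\leq 6q/\eta$, and the trivial bound again suffices.

Suppose then that $N\geq 1/\eta$. Apply Lemma \ref{blowup} to a graph on $N$ vertices which has at least $(1-\eta)\binom N2$ edges and is split into at most $KN$ induced matchings. The resulting graph has at most $(2q+K)N\leq n$ vertices, and we add isolated vertices to make the number exactly $n$. We have
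$$(N-1)q\geq(1-2\eta)\frac{nq}{2q+K}\geq(1-2\eta)(1-\eta)\frac n2.$$
The number of edges is therefore at least
$$(1-\eta)(N-1)^2q^2\geq(1-7\eta)\frac{n^2}{4}\geq\left(\frac14-\epsilon\right)n^2.$$
Every edge is in a triangle and no book has size greater than $q$. Hence $h(n,\frac14-\epsilon)\leq q$. \hfill$\Box$

\medskip

The second half of Corollary \ref{tradeoff} follows from Theorem \ref{books}, the estimate (\ref{polyrange}) and the lower bound of Potechin quoted in the introduction.

We next justify the remark made after Theorem \ref{books}. By the following standard deletion argument, a bound $h(n,c)\leq e^{o(\sqrt{\log n})}$ for any fixed $c>0$ would give graphs with $n^2e^{-o(\sqrt{\log n})}$ edges, each in exactly one triangle.

\begin{proposition}\label{barrier}
Let $n\geq 3$, $0<c<1/4$ and $h=h(n,c)$. There is an $n$-vertex graph with at least $cn^2/(20h^2)$ edges in which every edge lies in exactly one triangle.
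\end{proposition}
\begin{proof}
Take an $n$-vertex graph with at least $cn^2$ edges, each lying in between $1$ and $h$ triangles. It has $T\geq cn^2/3$ triangles. Call a pair of triangles {\it bad} if they share an edge. Call a triple of distinct triangles {\it bad} if they contain, respectively, the three edges of some triangle. There are at most $3hT/2$ bad pairs and at most $h^3T$ bad triples.

Select each triangle independently with probability $p=1/(10h^2)$, and then discard one member of every selected bad pair or triple. The expected number of triangles remaining is at least
$$pT\left(1-\tfrac32hp-h^3p^2\right)\geq pT/2.$$
Fix an outcome with at least this many. The remaining triangles are edge-disjoint, and their union contains no other triangle. This union has at least $3pT/2\geq cn^2/(20h^2)$ edges.
\end{proof}

\section{Rainbow progressions}\label{rainbowsection}

A midpoint-free coloring separates the two ends of a progression. To separate consecutive terms as well, we need $2y-x$ to be uncolored whenever $x\neq y$ have the same color. Balls do not help here, since extending a chord leads out of the ball. We use cubes instead, cut into boxes which shrink towards the faces. A subdivision of this kind, applied to a single cube, appears in \cite{PaTo}.

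\begin{lemma}\label{reflect}
Let $d$ be sufficiently large, let $\rho>0$ and let $S\subset\R^d$ be finite. There is a partial coloring of $S$ with at most $\exp(21d^{5/6}\log d)$ colors, leaving at most $4d^{-2}|S|$ points uncolored, with the following property. If $u$ and $v$ have the same color and $\rho\leq\|u-v\|\leq 2\rho$, then $2v-u$ is not a colored point of $S$.
\end{lemma}
\begin{proof}
Let $\sigma=\sqrt{d\log d}$ and rescale so that $\rho^2=4\sigma$. Translate $S$ by a uniformly random vector in $[0,1)^d$. For each point $u$ of $S$, the fractional parts $\{u_1\},\ldots,\{u_d\}$ are then independent and uniform. Let $g(u)=\sum_i\{u_i\}^2$. By Hoeffding's inequality,
\begin{equation}\label{hoeffding}
\Pr\left[|g(u)-d/3|>\sigma\right]\leq 2e^{-2\sigma^2/d}=2d^{-2}.
\end{equation}

Let $J=\lceil 3\log_2d\rceil$. Let $\mathcal I$ consist of the intervals $[2^{-j-1},2^{-j})$ and $(1-2^{-j},1-2^{-j-1}]$ for $1\leq j\leq J$, together with all their integer translates. These intervals are disjoint. If $x$ and $y$ lie in the same member of $\mathcal I$, then $x$, $y$ and $2y-x$ have the same integer part. A {\it box} is a product of $d$ members of $\mathcal I$. The probability that $u$ lies in no box is at most $d2^{-J}\leq d^{-2}$.

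Let $N(u)$ be the number of boxes within distance $2\rho$ of $u$, and let $\beta=d^{1/3}$. Summing $\exp(4\beta\rho^2-\beta\,\dist(u,B)^2)$ over all boxes $B$, we get
$$N(u)\leq e^{4\beta\rho^2}\prod_{i=1}^d\sum_{I\in\mathcal I}e^{-\beta\,\dist(u_i,I)^2}.$$
The $i$th factor depends only on $\{u_i\}$, so the factors are independent. Each has expectation
$$\sum_{I\in\mathcal I,\ I\subset(0,1)}\ \int_{\R}e^{-\beta\,\dist(x,I)^2}\,dx\leq 1+2J\sqrt{\pi/\beta}.$$
For large $d$, the expectation of $N(u)$ is therefore at most
$$\exp\left(16d^{5/6}\sqrt{\log d}+2\sqrt\pi Jd^{5/6}\right)\leq\exp(20d^{5/6}\log d).$$
Color the boxes independently and uniformly at random with $\lfloor\exp(21d^{5/6}\log d)\rfloor$ colors. Call $u$ {\it ambiguous} if it lies in a box and some other box within distance $2\rho$ of $u$ has the same color. This has probability at most $d^{-2}$.

Give $u$ the color of its box if it lies in a box, is not ambiguous and satisfies $|g(u)-d/3|\leq\sigma$. By (\ref{hoeffding}) and the estimates above, there is an outcome in which at most $4d^{-2}|S|$ points are uncolored.

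Suppose that $u$ and $v$ have the same color and $\rho\leq\|u-v\|\leq 2\rho$. As $u$ is not ambiguous, they lie in the same box. Thus $u$, $v$ and $w=2v-u$ lie in the same unit cube of the integer grid, and (\ref{parallelogram}) gives
$$g(u)+g(w)-2g(v)=2\|u-v\|^2\geq 8\sigma.$$
If $w$ were a colored point of $S$, the left-hand side would be at most $4\sigma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{rainbow}:}\hspace{1mm}
Let $\ell=\log n$, $d=\lceil\ell^{6/7}\rceil$ and $L=\lceil 2\ell^{1/7}\rceil$, so that $n\leq 2^{dL}$. Let $S=\phi([n])$. For large $n$, all nonzero distances in $S$ lie between $1$ and $2^{2L}$.

Partition $\{0,\ldots,2^L-1\}$ into $2L$ classes: the set $\{0\}$, the sets $\{2^{j-1},\ldots,2^j-1\}$ for $1\leq j\leq L-1$, and the images of these sets under $a\mapsto 2^L-1-a$. If $a$ and $b$ are in the same class, then $0\leq 2b-a\leq 2^L-1$.

We color $x\in[n]$ by recording
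\begin{itemize}
\item the class of each coordinate of $\phi(x)$;
\item for each $1\leq i\leq 2L$, the color of $\phi(x)$ given by Lemma \ref{reflect} with $\rho=2^{i-1}$;
\item the color of $x$ given by Theorem \ref{midpoint} with $\epsilon=1/(2\ell)$.
\end{itemize}
If any of these is undefined, $x$ is left uncolored. For large $n$, the proportion of uncolored elements is at most $8Ld^{-2}+1/(2\ell)\leq 1/\ell$. The logarithm of the number of colors is at most
$$d\log(2L)+42Ld^{5/6}\log d+100\,\Phi(n,1/(2\ell))=O(\ell^{6/7}\log\ell).$$

Let $x,y,z$ be distinct colored integers with $x+z=2y$. The third item ensures that $x$ and $z$ have different colors. Suppose that $x$ and $y$ have the same color. By the first item and Lemma \ref{digits}, we have $\phi(z)=2\phi(y)-\phi(x)$. The second item, at a scale containing $\|\phi(x)-\phi(y)\|$, then shows that $z$ is uncolored, a contradiction. By symmetry, $y$ and $z$ also have different colors. \hfill$\Box$

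\section{Concluding remarks}

\begin{itemize}
\item{\bf The exponent $2/3$}

In Proposition \ref{manyscales}, $\log n$ is of order $dL$ and the logarithm of the number of colors is of order $d+L\sqrt{d\lambda}$. The corresponding quantity in Behrend's construction is $d+L$. If the number of colors in Lemma \ref{onescale} could be reduced to $\exp(d^{o(1)})$ when $\lambda=O(\log d)$, the exponent $2/3$ in our results for fixed $\epsilon$ would become $1/2+o(1)$. We do not know whether this is possible. It would also be interesting to find the correct power of $\gamma$ in Corollary \ref{tradeoff}, which lies between $1/3$ and $1$.

\item{\bf Lower bounds}

We have not improved any of the known lower bounds. For the colorings in Theorem \ref{midpoint}, the theorem of Kelley and Meka rules out anything better than a bound of Behrend type, but we know of no such obstruction for general graphs. In particular, we do not know whether $h(n,c)\geq\log n$ for fixed $c>0$ and large $n$.

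\item{\bf The number of channels}

An argument of Meshulam, presented in \cite{AMS}, shows that $\Omega(\log(1/\delta))$ channels are needed if each is to consist of at most $n^{1+\delta}$ induced matchings. Theorem \ref{channels} reduces the gap in this problem from doubly exponential to exponential. By the lower bound in Corollary \ref{tradeoff}, the union bound in our proof cannot give fewer than about $1/\delta$ channels, so a logarithmic upper bound would need a different way of covering the complete graph.
\end{itemize}

\end{document}
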